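\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\sC}{\mathscr C}
\newcommand{\M}{\mathsf M}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\res}{\mathrm{res}}
\DeclareMathOperator*{\colim}{colim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Lagrangian Disjunction and $K$-Theory]{Lagrangian Disjunction and the $K$-Theory of Parametrized Spectra}
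\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homotopy type of the space of Hamiltonian isotopies that disjoin two exact Lagrangians in a Liouville manifold, after stabilization. If the space of paths between the Lagrangians is trivially polarized, then the space of disjunctions is either empty or weakly equivalent to the stable pseudoisotopy space of the path space. It is therefore computed by the algebraic $K$-theory of parametrized spectra. This is a stable parametrized $h$-cobordism theorem for Floer theory. The main tool is a duality theorem which converts the absence of trajectories of a perturbed Floer equation into a Hamiltonian isotopy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}

Cohen, Jones, and Segal~\cite{cjs} proposed that a Floer function on a polarized infinite-dimensional manifold should have a stable homotopy type. Douglas~\cite{douglas} identified where that type must live. It is a twisted parametrized spectrum, or \emph{specter}, over the manifold, and the twist is given by the polarization. For the space of paths between two exact Lagrangians this specter has since been constructed~\cite{large,ho}. Behind the program lies a more basic question, raised at the start of~\cite{douglas}: how does Floer theory depend on the Floer function? Invariance theorems say that certain data do not change when the function does. They do not describe the space of functions, and they do not say whether homotopy theory sees all of it.

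In finite dimensions this question is the subject of Cerf theory. Its central object is the space of functions without critical points on a product $M\times[0,1]$, which is the pseudoisotopy space of $M$. Let $\sC(M)$ be its stabilization. It depends only on the homotopy type of $M$, and it extends to all spaces by passage to colimits. The stable parametrized $h$-cobordism theorem of Waldhausen, Jahren, and Rognes~\cite{wjr} gives
\[
\sC(Y)\simeq\Omega^2\Wh(Y),\qquad A(Y)\simeq Q(Y_+)\times \Wh(Y).
\]
Here $\Wh$ is the smooth Whitehead space, and $A(Y)$ is the algebraic $K$-theory of finite parametrized spectra over $Y$, that is, of finite specters with trivial twist.

We prove the corresponding theorem in Floer theory. Let $L_0$ and $L_1$ be exact Lagrangians in a Liouville manifold $X$, and let $\cP$ be the space of paths from $L_0$ to $L_1$. An action functional on $\cP$ has no critical points exactly when its Hamiltonian disjoins the two Lagrangians. Let $\cD_N$ be the space of Hamiltonians on $X\times\C^N$ that disjoin $L_0\times\R^N$ from $L_1\times i\R^N$, and let $\cD=\colim_N\cD_N$. Precise definitions are in section~\ref{pairs}.

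\begin{theorem}\label{main}
Suppose that the pair $(L_0,L_1)$ is trivially polarized. Then $\cD$ is either empty, or there are weak homotopy equivalences
\[
\cD\;\simeq\;\sC(\cP)\;\simeq\;\Omega^2\Wh(\cP).
\]
\end{theorem}

The hypothesis is the usual one under which the Floer homotopy type is an ordinary parametrized spectrum. The conclusion says that the stable space of disjunctions remembers nothing of the symplectic manifold beyond the homotopy type of the path space. For example, if $\cP$ is simply connected, then a disjunction is stably unique up to deformation. On the other hand there are always families of disjunctions of infinite order in dimensions $3,7,11,\ldots$, and two cotangent fibres of $T^*S^2$ can be stably disjoined in infinitely many inequivalent ways.

The closest earlier work is that of Eliashberg and Gromov~\cite{eg}. They used generating functions to detect pseudoisotopies in spaces of Lagrangians that miss the zero section of a cotangent bundle. Kragh~\cite{kragh} and Courte and Porcelli~\cite{cp} developed related invariants of Lagrangians in cotangent bundles. In more general symplectic manifolds, M.~Sullivan~\cite{msullivan} and Abouzaid and Kragh~\cite{ak} extracted Whitehead torsion from Floer complexes. These results supply obstructions. Theorem~\ref{main} holds without generating functions, and it shows that the $K$-theoretic invariants are complete in every degree and that all their values occur. In smooth topology the analogous result is the disjunction theorem of Hatcher and Quinn~\cite{hq}, where bordism of the path space takes the place of $K$-theory.

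Completeness requires us to build Hamiltonian isotopies out of information about holomorphic curves. Without stabilization this is difficult even for one holomorphic strip joining two intersection points; see~\cite{smith}. We build the isotopies by convex duality. The condition that a function decrease along the Floer flow is a linear inequality. If the inequality has no solution, then the Hahn--Banach theorem produces an invariant measure, and the superposition principle of Ambrosio and Trevisan~\cite{at} produces a Floer trajectory. The duality is modelled on D.~Sullivan's theory of foliation cycles~\cite{dsullivan}. Our finite-dimensional models adapt the reduction of Conley and Zehnder~\cite{cz} and Mukherjea's filtration of a Fredholm manifold~\cite{mukherjea}.

The theorem has two limitations. We give no bound on the number of stabilizations. We also do not treat nontrivial polarizations, for which we only state a conjecture.

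\subsection{Overview}

The proof passes through four descriptions of one space, listed in table~\ref{dictionary}.

In section~\ref{functions} we enlarge the class of Hamiltonian action functionals by allowing perturbations that are nonlocal in time. After stabilization, this does not change the space of functionals without critical points. In section~\ref{flows} we replace functionals by flows. The main result there is theorem~\ref{lyapunov}: a perturbed Floer flow without bounded trajectories has a Lyapunov function. Neither section uses the polarization.

In section~\ref{models} we use a trivialization of the polarization to construct a flow with an exhausting sequence of finite-dimensional invariant manifolds, and we compute the colimit of their pseudoisotopy spaces. Section~\ref{comparison} compares perturbations of the infinite-dimensional flow with perturbations of these models, and proves theorem~\ref{main}. Section~\ref{examples} contains examples and the conjectural twisted statement.

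\begin{table}[h]
\begin{tabular}{|c|l|c|}
\hline
Space & Elements & Section\\
\hline
$\cD$ & Hamiltonians without chords & \ref{pairs}\\
$\cF$ & Floer functions without critical points & \ref{nonlocal}\\
$\cV$ & Floer flows with a Lyapunov function & \ref{duality}\\
$\colim_j C(\Omega_j)$ & finite-dimensional flows without bounded orbits & \ref{pseudo}\\
\hline
\end{tabular}
\vspace{6pt}
\caption{Four models for the stable space of disjunctions.}\label{dictionary}
\end{table}

\section{Spaces of Floer Functions}\label{functions}

We first fix the geometric setting. We then show that stabilization turns nonlocal perturbations of the action into Hamiltonian ones.

Throughout, a \emph{family} is parametrized by a finite complex $Z$. Families are jointly continuous, and any bound required of a single object is required uniformly in the parameter. Our spaces are understood through their families, and $[Z,-]$ denotes homotopy classes of families.

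\subsection{Lagrangian Pairs and Their Polarizations}\label{pairs}

Start with a finite type Liouville manifold $(X,\omega=d\lambda)$ and two exact Lagrangians, with $\lambda|_{L_i}=df_i$. Each is closed or conical at infinity, and they do not meet at infinity. Their $N$-th \emph{stabilization} is
\[
X_N=X\times\C^N,\qquad L_0\times\R^N,\qquad L_1\times i\R^N.
\]
A \emph{pair} is anything obtained from such data by stabilizations and compactly supported Hamiltonian isotopies of $L_1$.

Fix a compatible almost complex structure $J$ that is conical at infinity on the Liouville factor and standard on the linear factors. In the metric $\omega(\cdot,J\cdot)$, the manifold and the Lagrangians have bounded geometry and $\lambda$ has at most linear growth. We also have the following two properties.
\begin{itemize}
\item[(G1)] For each $R$, the paths of length at most $R$ from $L_0$ to $L_1$ lie in a compact set.
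\item[(G2)] There is a constant $c_0$ such that $|\int_c\lambda|\le c_0\,\mathrm{length}(c)^2$ for every loop $c$. For an arc with both ends on $L_i$, the same bound holds for $|\int_c\lambda-f_i(c(1))+f_i(c(0))|$.
\end{itemize}
On the Liouville factor, (G2) is the usual local inequality for curves that are short compared with one plus their distance from the core; here one uses the scaling of the conical end. For other curves it follows from the growth of $\lambda$. It passes to products by adding, and it is preserved by compactly supported isotopies. We choose $c_0$ to work for all stabilizations of the given pair.

Comparing $TL_0$ with $TL_1$ along a path defines the polarization $\cP\to U/O$. We ask that it be trivial at a finite stage.

\begin{defn}
A pair is \emph{trivially polarized} if, after some stabilization, there are unitary isomorphisms
\[
\theta_\gamma(t)\colon T_{\gamma(0)}L_0\otimes\C\to T_{\gamma(t)}X,
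\]
continuous in $t$ and in the continuous path $\gamma$, such that $\theta_\gamma(0)$ is the canonical isomorphism and $\theta_\gamma(1)(iT_{\gamma(0)}L_0)=T_{\gamma(1)}L_1$.
\end{defn}

This holds whenever $TX$ is stably the complexification of a real bundle and the resulting stable Gauss maps $L_i\to U/O$ are null-homotopic. Indeed, one transports along $\gamma$ using a connection on the real bundle and corrects at the two ends by the null-homotopies.

\begin{defn}
The space $\cD_N$ consists of the smooth Hamiltonians on $[0,1]\times X_N$ that are bounded, have bounded gradient, and have no time-one chord from $L_0\times\R^N$ to $L_1\times i\R^N$. Pullback defines $\cD_N\to\cD_{N+1}$, and $\cD=\colim_N\cD_N$.
\end{defn}

By (G1), cutting off a Hamiltonian slowly and far away creates no chords. Hence $\cD_N$ is weakly equivalent to its subspace of compactly supported Hamiltonians.

If $\cD$ is not empty, we may stabilize and apply a compactly supported isotopy to make the Lagrangians disjoint. This changes neither $\cD$, nor the homotopy type of $\cP$, nor the triviality of the polarization. \emph{From now on we assume that $L_0\cap L_1=\emptyset$.}

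\subsection{Nonlocal Perturbations}\label{nonlocal}

Let $\cP_N$ be the space of $H^1$ paths between the Lagrangians of the $N$-th stabilization. Put
\[
\cA(\gamma)=-\int\gamma^*\lambda+f_1(\gamma(1))-f_0(\gamma(0)),\qquad e(\gamma)=\int_0^1|\dot\gamma|^2\,dt .
\]
The $L^2$-gradient of $\cA$ is $J\dot\gamma$. By (G1), each set $\{e\le R\}$ is compact in the uniform topology. On such a set, uniform convergence implies weak $L^2$ convergence of $\dot\gamma$. The action is bounded on $\{e\le R\}$ independently of $N$, and $e$ has a positive lower bound on $\cP_N$.

\begin{defn}
A \emph{cylinder function} on $\cP_N$ is a function
\[
G(\gamma)=g\Big(\int_0^1h(t,\gamma(t))\,dt\Big),
\]
where $g\colon\R^r\to\R$ is smooth and $h\colon[0,1]\times X_N\to\R^r$ is smooth and bounded with bounded gradient. A \emph{Floer function} is a function $\cA+G$ with $G$ a cylinder function. We write $\cF_N$ for the space of Floer functions without critical points, and $\cF=\colim_N\cF_N$.
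\end{defn}

The gradient $\nabla G(\gamma)$ is a uniformly bounded vector field along $\gamma$, and it depends continuously on $\gamma$ in the uniform topology. In families we require joint continuity of $G$ and $\nabla G$. For $R$ large there are no critical points outside $\{e\le R\}$. On that compact set $\|J\dot\gamma+\nabla G\|$ is lower semicontinuous. Having no critical points is therefore an open condition in families.

\begin{prop}\label{local}
The inclusion $\cD\to\cF$, $H\mapsto\cA+\int H$, is a weak equivalence.
\end{prop}

\begin{proof}
Consider a family $\cA+G_z$ in $\cF_N$ over a disc, Hamiltonian near the boundary. By openness we may replace it by a partition of unity combination of finitely many of its members. Then
\[
G_z=\int H_z+g_z\Big(\int h\Big),
\]
where $h$ takes values in $\R^r$, each $g_z$ has compact support, and $g_z=0$ on the boundary of the disc.

Stabilize by $T^*\R^{2r}$, with base coordinates $b=(w,\xi)$. As Lagrangians take the zero section and the graph of $dQ$, where $Q=-\xi\cdot w$. This pair is linearly symplectomorphic to $(\R^{2r},i\R^{2r})$. If a perturbation $\Gamma$ does not involve the fibre coordinates, then Hamilton's equations force $b(t)$ to be constant. The critical points of the perturbed action then correspond to those of
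\[
\cA(\gamma)+\Gamma(\gamma,b)+Q(b)\qquad\text{on }\cP_N\times\R^{2r}.
\]

Choose $\beta\colon\R^r\to\R^r$ with compact support, equal to the identity on a ball whose radius exceeds every $|\nabla g_z|$. Put
\[
\Gamma_{\sigma,\tau}=\int H_z+(1-\tau)\,g_z\Big(\int h\Big)+\int_0^1\big[\tau g_z(w(t))+\sigma\,\beta(\xi(t))\cdot h(t,\gamma(t))\big]\,dt .
\]
Let $(\sigma,\tau)$ move along the segments from $(0,0)$ to $(1,0)$ to $(1,1)$. At a critical point, variation in $w$ gives $\xi=\tau\nabla g_z(w)$, so $\beta$ is the identity near $\xi$. Variation in $\xi$ gives $w=\sigma\int h$. Along the two segments these equations imply $\sigma\xi=\tau\nabla g_z(\int h)$. Variation in $\gamma$ then gives $d(\cA+G_z)=0$, which is impossible.

We have thus constructed a homotopy in $\cF_{N+2r}$. It starts at the stabilization of our family, it ends in $\cD_{N+2r}$, and over the boundary of the disc it stays in $\cD_{N+2r}$.
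\end{proof}

\section{Floer Flows and Lyapunov Functions}\label{flows}

Flows are easier to modify than functions, since they can be cut off in arbitrarily small regions. In this section we show that one can always return from flows to functions.

\subsection{An A Priori Estimate}

Define $\alpha$ by $2\alpha=\min\{1/4,\,1/(6\pi c_0)\}$. Let $\cK(\rho)$ be the set of paths between the two Lagrangians in $X_N$ whose $\alpha$-H\"older seminorm is at most $\rho$. It is compact in the uniform topology. Give $\cK_\infty=\bigcup_\rho\cK(\rho)$ the colimit topology. Each set $\{e\le R\}$ lies in some $\cK(\rho)$. To speak of continuity of objects defined along varying paths, we embed $TX$ in a trivial bundle.

\begin{defn}
A \emph{base field} is a vector field
\[
V_0(\gamma)=-\M(\gamma)J\dot\gamma,\qquad \M=1+b+B .
\]
Here $b(\gamma)$ is a continuous field of endomorphisms along $\gamma$ with $|b|\le\frac1{10}$, and $B(\gamma)\colon L^2\to L^4$ is a linear map of norm at most $\frac1{10}$. Both depend norm-continuously on $\gamma\in\cK_\infty$.

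A \emph{perturbation} is a continuous assignment $\Delta(\gamma)\in L^4(\gamma^*TX_N)$ on $\cK_\infty$ whose \emph{size} $\sup_\gamma\|\Delta(\gamma)\|_4$ is finite.

A \emph{trajectory} of $V=V_0+\Delta$ on an interval $I$ is a map $u\colon I\times[0,1]\to X_N$, of class $W^{1,2}$ over compact subintervals, such that $u(s)\in\cP_N$ and $\partial_su=V(u(s))$ for almost every $s$. It is \emph{entire} if $I=\R$.
\end{defn}

Stokes' formula holds for $W^{1,2}$ maps with these boundary conditions, on almost every disc, half-disc, and rectangle. To see this, subtract an exact form from $\lambda$ so that it pulls back to zero on both Lagrangians, and cut it off at infinity with uniformly bounded differential. Up to an exact form, the result is a sum $\sum p_k\,dx_k$ in which the functions $p_k$ vanish on the Lagrangians. Each $p_k\circ u$ has zero trace on the boundary lines, so smooth approximation applies. Dominated convergence removes the cutoff.

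In particular, if $u(s_0)$ and $u(s_1)$ lie in $\cP_N$, then
\begin{equation}\label{energy}
\cA(u(s_1))-\cA(u(s_0))=\int_{s_0}^{s_1}d\cA(V)\,ds .
\end{equation}
To get this for the given $s_0$ and $s_1$, extend $u$ constantly in $s$ beyond them.

\begin{lemma}\label{apriori}
Put $R_j=12j^2$ for $j\ge1$. There are constants $\rho_j$, independent of $N$ and of the base field, such that the following hold whenever $V=V_0+\Delta$ and $\Delta$ has size at most $j$.
\begin{enumerate}
\item $d\cA(V)\le-\frac12e+j^2$ everywhere, and $d\cA(V)\le-\frac12 e$ where $e\ge R_j$.
\item Let $u$ be a trajectory on a compact interval with both endpoints in $\{e\le R_j\}$. Then $\int e(u(s))\,ds\le\rho_j$ over every unit subinterval, and $u$ is $\alpha$-H\"older with constant $\rho_j-1$ on every unit square.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $d\cA(V)\le-\frac45e+j\sqrt e$.

Let $a$ bound the oscillation of $\cA$ on $\{e\le R_j\}$. The set $I_0$ of times at which $u(s)\in\{e\le R_j\}$ is closed. By \eqref{energy} and (1), we have $\int e\le2a$ over each complementary interval of $I_0$. Likewise $\int e\le 2a+2j^2$ over any interval of length at most one with ends in $I_0$. Hence $\int e\le6a+2j^2$ over every unit interval.

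Extend $u$ constantly beyond its ends. Then
\[
\partial_su+J\partial_tu=-bJ\partial_tu+\zeta .
\]
On the original interval $\|\zeta(s)\|_4\le j+\sqrt{e(u(s))}$. On the extension we take $b=0$, and $\|\zeta(s)\|_2^2\le R_j$.

Let $D_r$, for $r\le\frac12$, be a disc in the strip or a half-disc centred on its boundary, and put $E(r)=\int_{D_r}|du|^2$. H\"older's inequality in $t$ gives $\int_{D_r}|\zeta|^2\le Cr^{1/2}$, where $C$ depends only on $j$. The identity
\[
|du|^2=2\omega(\partial_su,\partial_tu)+|\partial_su+J\partial_tu|^2,
\]
Stokes' formula, and (G2) give, for almost every $r$,
\[
E(r)\le3\int_{D_r}u^*\omega+3Cr^{1/2}\le6\pi c_0\,rE'(r)+3Cr^{1/2}.
\]
By the choice of $\alpha$, the derivative of $r^{-2\alpha}E(r)$ is bounded below by a constant times $-r^{-2\alpha-1/2}$, which is integrable. So $E(r)\le C'r^{2\alpha}$. Morrey's lemma, applied to the real functions $\mathrm{dist}(u,x)$ for $x\in X_N$, gives the H\"older bound with a constant independent of $N$.
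\end{proof}

We enlarge the constants so that $\rho_{j+1}\ge\rho_j+1$ and $\{e\le R_j\}\subset\cK(\rho_j-1)$, and we write $\cK_j=\cK(\rho_j)$.

\subsection{The Duality Theorem}\label{duality}

A Floer function $F$ is a \emph{Lyapunov function} for $V$ if $dF(V)<0$ at every point of $\cP_N$.

We use the following superposition principle~\cite[Theorem 7.1]{at}. Let $\mu$ be a Borel probability measure on $\R^{\mathbb N}$, and let $c=(c^k)$ be a Borel vector field with $\mu$-integrable components. Suppose $\int dg(c)\,d\mu=0$ for every smooth function $g$ of finitely many coordinates that is bounded with bounded gradient. Then for each $T$ there is a probability measure on the coordinatewise absolutely continuous solutions of $\dot x=c(x)$ on $[0,T]$, whose marginal at every interior time is $\mu$.

\begin{theorem}\label{lyapunov}
Let $V=V_0+\Delta$, where $\Delta$ has size at most $j$. If $V$ has no entire trajectory contained in $\cK(\rho_j-1)$, then $V$ has a Lyapunov function.
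\end{theorem}

\begin{proof}
Put $q=-d\cA(V)$. We seek a cylinder function $G$ with $dG(V)<q$. Suppose there is none.

The quadratic part $\langle J\dot\gamma,\M J\dot\gamma\rangle$ of $q$ is positive definite, with continuous coefficients. So $q$ is lower semicontinuous on each set $\{e\le R\}$. Moreover $q\ge\frac12e-j^2$. For a cylinder function $G$, the function $dG(V)$ is continuous on each set $\{e\le R\}$ and is $O(1+\sqrt e)$.

Given cylinder functions $G_1,\dots,G_k$, consider the set
\[
\big\{\big(dG_1(V),\dots,dG_k(V),\,q+t\big)(\gamma)\;:\;\gamma\in\cP_N,\ t\ge0\big\}\subset\R^{k+1}.
\]
Suppose its closed convex hull misses the origin. Separation gives $a\ge0$, $\epsilon>0$, and $G$ in the span of the $G_i$ such that $aq-dG(V)\ge\epsilon$. Since $q$ is bounded below, we can increase $a$ slightly and assume $a>0$. Then $G/a$ is a solution, contrary to our supposition.

So for all $G_1,\dots,G_k$ and all $\epsilon\in(0,1)$ there is a probability measure on $\cP_N$ with
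\[
\Big|\int dG_i(V)\Big|\le\epsilon\quad(1\le i\le k),\qquad\int q\le\epsilon .
\]
These measures have $\int e\le2j^2+2$. They are therefore tight in the uniform topology, and each $dG(V)$ is uniformly integrable with respect to them. A limit point of this net is a probability measure $\mu$ with
\[
\int e\,d\mu<\infty,\qquad\int q\,d\mu\le0,\qquad\int dG(V)\,d\mu=0\ \text{ for every }G .
\]
Since $q>0$ where $e\ge R_j$, the number $m=\mu\{e\le R_j\}$ is positive.

Choose a sequence $h_k\in C_c^\infty([0,1]\times X_N)$ that is $C^1$-dense among the functions supported in each member of a compact exhaustion. The cylinder functions $x_k=\int h_k$ define an injection $\cP_N\to\R^{\mathbb N}$. It is continuous on each compact set $\{e\le R\}$, so it is a Borel isomorphism onto its image. Apply the superposition principle to the image of $\mu$ and the field $c^k=dx_k(V)$.

By Fubini's theorem, almost every resulting curve comes from paths $u(s)\in\cP_N$, defined for almost every $s$, with $\int_0^Te(u(s))\,ds<\infty$. The equations $\dot x_k=dx_k(V)$ say that $\partial_su=V(u)$ in the sense of distributions. Thus $u$ is of class $W^{1,2}$ and is a trajectory.

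The expected time that $u$ spends in $\{e\le R_j\}$ is $mT$. Letting $T$ grow, we obtain arbitrarily long trajectories with both endpoints in $\{e\le R_j\}$. Centre their intervals at $0$. By lemma~\ref{apriori}, a subsequence converges locally uniformly and weakly in $W^{1,2}_{\mathrm{loc}}$. The equation is linear in the derivatives, and its coefficients are continuous on $\cK_j$. So the limit is an entire trajectory in $\cK(\rho_j-1)$, a contradiction.
\end{proof}

Fix a base field on $\cP=\cP_0$, and extend it to each $\cP_N$ by the field $-i\partial_t$ on the linear factors. Let $\cV_N$ be the space of perturbations $\Delta$ on $\cP_N$ for which $V_0+\Delta$ has a Lyapunov function. Pullback defines $\cV_N\to\cV_{N+1}$, and we put $\cV=\colim_N\cV_N$.

\begin{prop}\label{FV}
There is a natural bijection $[Z,\cF]\cong[Z,\cV]$. Every family in $\cV$ has a family of Lyapunov functions.
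\end{prop}

\begin{proof}
If $F=\cA+G$ has no critical points, it is a Lyapunov function for
\[
-\M\nabla F=V_0-\M\nabla G .
\]
This assigns a family in $\cV$ to each family in $\cF$.

Conversely, the inequality $dF(V)<0$ holds outside a set $\{e\le R\}$ that depends only on the bounds for $\nabla G$ and $\Delta$. On that compact set $dF(V)$ is upper semicontinuous. So a Lyapunov function for one member of a family also works for nearby members, and a partition of unity gives a family of Lyapunov functions.

The inequality $dF(V)<0$ is convex in $F$ and in $\Delta$ separately. The two constructions are therefore well defined and mutually inverse on homotopy classes.
\end{proof}

\section{Finite-Dimensional Models}\label{models}

We now assume that the polarization is trivial, and we stabilize so that the frames $\theta_\gamma$ exist on $X$ itself. We will choose the base field so that its high frequencies obey a linear equation. The paths without high frequencies then form finite-dimensional invariant manifolds.

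\subsection{A Fredholm Section}

Call a function on $\cK_\infty$ \emph{smooth} if it agrees with a cylinder function on each $\cK_j$.

\begin{lemma}\label{partition}
If $S\subset U\subset\cK_\infty$ with $S$ compact and $U$ open, then there is a smooth function with values in $[0,1]$ that equals $1$ on $S$ and is supported in $U$. Every open cover has a subordinate smooth partition of unity with only finitely many nonzero terms on each $\cK_j$.
\end{lemma}

\begin{proof}
Cylinder functions separate points. By the Stone--Weierstrass theorem, any two disjoint compact sets of paths are separated by a cylinder function that is $1$ near one set and $0$ near the other.

Suppose $S\subset\cK_j$. Choose cylinder functions $\chi_j,\chi_{j+1},\dots$ with values in $[0,1]$ as follows. The function $\chi_j$ equals $1$ near $S$. For $i>j$, the function $\chi_i$ equals $1$ near $\cK_{i-1}$. For each $i$, the product $\chi_j\cdots\chi_i$ vanishes on a uniform neighbourhood $O_i$ of $\cK_i\setminus U$. The induction continues because $\cK_{i+1}\setminus(U\cup O_i)$ is compact and misses $\cK_i$. The infinite product is the required function.

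For the second claim, choose a sequence of such functions $\psi_a$, subordinate to the cover, so that each $\cK_j$ is covered by finitely many of the sets $\{\psi_a=1\}$. The functions $\psi_a\prod_{a'<a}(1-\psi_{a'})$ form the partition.
\end{proof}

Choose metrics $g_t$ on $X$, for $t\in[0,1]$, which have bounded geometry and are uniformly equivalent to the given one, and for which $L_t$ is totally geodesic when $t=0,1$. Cover the path space $\cK_\infty$ of $X$ by uniform balls of radius at most $r$ about smooth paths $\gamma_a$. Let $\{\ell_a\}$ be a subordinate smooth partition of unity.

For a path $\gamma$, let $\sigma_\gamma(t)$ be the $g_t$-centre of mass of the points $\gamma_a(t)$ with weights $\ell_a(\gamma)$. Then $\sigma_\gamma$ is a smooth path from $L_0$ to $L_1$ within $O(r)$ of $\gamma$. Put $E_\gamma=T_{\sigma_\gamma(0)}L_0$, with the metric connection pulled back from $L_0$. Refining the cover if necessary, we average smooth approximations to the frames $\theta$ with the same weights. This gives unitary frames
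\[
\theta(t)\colon E_\gamma\otimes\C\to T_{\sigma_\gamma(t)}X
\]
that satisfy the same boundary conditions and depend smoothly on $t$ and on the weights. Define
\[
\eta(\gamma)(t)=\theta(t)^{-1}\exp_{\sigma_\gamma(t)}^{-1}\gamma(t)\in E_\gamma\otimes\C .
\]
On $\cP_N$, we append to $\eta$ the components of the path in $\C^N$.

The path $\eta(\gamma)$ starts in $E_\gamma\oplus\R^N$ and ends in $i(E_\gamma\oplus\R^N)$. With these boundary conditions $A=i\partial_t$ is self-adjoint. Its eigenvalues are $\pi(k+\frac12)$ for $k\in\Z$, and each eigenspace is a copy of $E_\gamma\oplus\R^N$.

The covariant derivative of the section $\eta$ is
\begin{equation}\label{Tkappa}
\nabla\eta=T+\kappa .
\end{equation}
Here $T$ is the pointwise isomorphism obtained by differentiating with the weights held fixed. The operator $\kappa$ has finite rank, since it factors through the differentials $d\ell_a$. It maps $L^2$ to $C^0$, and it is norm-continuous on $\cK_\infty$. If $\gamma$ is of class $H^1$, then the image of $\kappa$ consists of $H^1$ paths that satisfy the boundary conditions. We fix $r$ so small that $|T^{-1}iT-J|\le\frac1{10}$ and $T$, $T^{-1}$ are uniformly bounded.

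\subsection{A Split Base Field}

Given integers $n_1<n_2<\cdots$, let $P_j$ be the projection onto the modes with eigenvalues in $(-\pi n_j,\pi n_j)$ coming from $E_\gamma$ and from the first $j$ linear factors. It is zero on any further linear factors. Whenever we use the index $j$, we stabilize so that $N\ge j$. Put
\[
v_j=(1-P_j)\eta .
\]

After reflection, the $P_j$ are partial sums of Fourier series. By M.~Riesz's theorem they are bounded on $L^4$, uniformly in $j$ and $N$, and they converge strongly to the identity.

\begin{prop}\label{split}
There are integers $n_j$, a constant $c\ge2$, and a base field $V_0$ with the following properties.
\begin{enumerate}
\item On a neighbourhood of $\cK_j$, the operator $\nabla v_j$ maps onto the image of $1-P_j$. There is a continuous family of projections $\Pi_j$ onto its kernel with
\[
\|\Pi_j\zeta\|_4\le c\|\zeta\|_4,\qquad\|\zeta-\Pi_j\zeta\|_4\le c\|\nabla v_j(\zeta)\|_4 .
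\]
\item On $\cK_j$ we have $\nabla v_j(V_0)=-Av_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Everything is linear on the added factors, so it is enough to work on $X$. Start with $V^{(0)}=-T^{-1}iT\dot\gamma$. We have $\partial_t\eta=T\dot\gamma+y(\gamma)$, where $y(\gamma)\in C^0$ depends continuously on $\gamma$. By \eqref{Tkappa},
\[
\nabla\eta(V^{(0)})=-A\eta+iy+\kappa V^{(0)} .
\]
Choose a smooth function $h$ on $X$ that is $0$ on $L_0$ and $1$ on $L_1$. Then $y=y\int dh(\dot\gamma)$. We can therefore write
\[
\nabla\eta(V^{(0)})=-A\eta+K_0\dot\gamma ,
\]
where $K_0(\gamma)\colon L^2\to L^4$ is a norm-continuous family of compact operators.

Suppose that $V^{(j-1)}$ has been constructed, and that it satisfies the same formula with a family $K_{j-1}$ of compact operators. As $n_j\to\infty$, both $(1-P_j)\kappa$ and $(1-P_j)K_{j-1}$ tend to zero in norm, uniformly on $\cK_j$. For large $n_j$, the operator
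\[
S_j=T^{-1}\big(1+(1-P_j)\kappa T^{-1}\big)^{-1},
\]
restricted to the image of $1-P_j$, is therefore a right inverse to $\nabla v_j$ near $\cK_j$. Its norm is bounded independently of $j$. Set $\Pi_j=1-S_j\nabla v_j$. This proves (1).

Choose a smooth cutoff $\chi_j$ that equals $1$ on $\cK_j$ and is supported close to it. Set
\[
V^{(j)}=V^{(j-1)}-\chi_jS_j(1-P_j)K_{j-1}\dot\gamma .
\]
We can arrange that the correction has norm less than $2^{-j}/10$ as an operator $L^2\to L^4$. The correction is compact, so the induction continues. By construction $(1-P_j)K_j=0$ on $\cK_j$. All later corrections therefore vanish on $\cK_j$, and $V_0=\lim V^{(j)}$ is a base field satisfying (2).
\end{proof}

Property (2) will be used in the following way. Suppose that a trajectory lies in $\cK_j$ and satisfies $\nabla_sv_j=-Av_j$. The norm of the positive spectral part of $v_j$ then decays exponentially, and the norm of the negative part grows exponentially. Consequently
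\begin{equation}\label{vanish}
v_j\equiv0\quad\text{if the trajectory is entire, or if $v_j=0$ at both endpoints.}
\end{equation}

Let $W_j$ be the set of paths with $v_j=0$ and H\"older seminorm less than $\rho_j$. It does not depend on $N\ge j$. Its elements are smooth paths, and on $\{v_j=0\}\cap\cK_j$ the uniform and smooth topologies agree.

By proposition~\ref{split}(1) and the regularity of the image of $\kappa$, the section $v_j$ over $\cP_N$ is transverse to zero along $W_j$. Since $\nabla\eta$ has index zero, $W_j$ is a smooth manifold whose dimension is the rank of $P_j$. Its tangent bundle is $\ker\nabla v_j$. The field $V_0$ restricts to a smooth vector field on $W_j$, and $W_j\subset W_{j+1}$.

\begin{defn}
Let $\Omega_j$ be the union of all $V_0$-trajectories, including those of length zero, that have both endpoints in $W_j\cap\{e<R_j\}$.
\end{defn}

\begin{lemma}\label{omega}
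\begin{enumerate}
\item The set $\Omega_j$ is open in $W_j$ and is contained in $\cK(\rho_j-1)$. Every $V_0$-trajectory with endpoints in $\Omega_j$ lies in $\Omega_j$.
\item The union of the trajectories with endpoints in a given compact subset of $\Omega_j$ is compact. After multiplying $V_0$ by a positive function, $(\Omega_j,V_0)\cong(M_j\times\R,\partial_s)$ for some manifold $M_j$.
\item The map $\colim_j\Omega_j\to\colim_N\cP_N\simeq\cP$ is a weak equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By lemma~\ref{apriori} and \eqref{vanish}, the trajectories in the definition lie in $\cK(\rho_j-1)$ and are orbits of $V_0|_{W_j}$. Openness follows from continuous dependence on initial conditions. The last assertion follows by concatenating trajectories.

(2) The action decreases along $V_0$ at a rate bounded away from zero, so the trajectories in question have bounded duration. They lie in the compact subset $\{v_j=0\}\cap\cK(\rho_j-1)$ of $W_j$. Their union is therefore compact. Once we rescale $V_0$ to be complete on $\Omega_j$, it generates a proper action of $\R$. A manifold with a proper $\R$-action is a product.

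(3) Consider a compact subset of $\cP_N$ in the $H^1$ topology. Near each of its points $\gamma$, use the chart $x\mapsto\gamma_x$ given by
\[
\gamma_x=\exp_{\sigma_\gamma}\theta\,(\eta(\gamma)+x).
\]
We solve $v_i(\gamma_x)=0$ for $x$ in the image of $1-P_i$. The projections $P_i$ are uniformly bounded on $H^1$. As $i\to\infty$, both $v_i(\gamma)$ and $(1-P_i)\kappa$ tend uniformly to zero in $H^1$ norms. For large $i$, the contraction principle therefore gives a small solution. It is continuous in $\gamma$, and it is zero when $\gamma\in W_i$. This deforms the compact set into $W_i\cap\{e<R_i\}\subset\Omega_i$, fixing the points already in $W_i$.
\end{proof}

\subsection{Pseudoisotopies of the Models}\label{pseudo}

Let $C(\Omega_j)$ be the space of continuous, compactly supported vector fields $Y$ on $\Omega_j$ such that no entire orbit of $V_0+Y$ stays in a compact set. This is an open condition, so we may equally use smooth fields. Following orbits from $M_j\times\{-\infty\}$ to $M_j\times\{+\infty\}$ identifies $C(\Omega_j)$, up to weak equivalence, with the space of compactly supported pseudoisotopies of $M_j$.

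Let $Y$ be a family supported in a compact set $S\subset\Omega_j$, and let $i>j$. Call a relatively compact neighbourhood of $S$ in $\Omega_i$ \emph{thin} if every $V_0$-orbit with endpoints in it has H\"older seminorm less than $\rho_j$ throughout. By lemma~\ref{omega}, every sufficiently small neighbourhood is thin.

\begin{defn}
A \emph{suspension} of $Y$ to level $i$ is a family of vector fields $Y'$ on $\Omega_i$, supported in a thin neighbourhood of $S$, with $Y'|_{W_j}=Y$ and $\nabla v_j(Y')=0$.
\end{defn}

Suspensions lie in $C(\Omega_i)$. Indeed, a bounded entire orbit of $V_0+Y'$ must meet the support of $Y'$ at arbitrarily large positive and negative times, since elsewhere the action decreases at a definite rate. The orbit therefore lies in $\cK_j$. By \eqref{vanish} it lies in $W_j$, and by lemma~\ref{omega} it is a bounded orbit of $V_0+Y$ in $\Omega_j$. There are no such orbits.

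Suspensions supported in a given thin neighbourhood form a convex set. We therefore obtain maps
\[
s\colon[Z,C(\Omega_j)]\to[Z,C(\Omega_i)].
\]
By taking the supports small, one sees that these maps compose correctly.

\begin{prop}\label{tower}
There is a natural bijection $\colim_j[Z,C(\Omega_j)]\cong[Z,\sC(\cP)]$.
\end{prop}

\begin{proof}
The section $v_j$ identifies the normal bundle of $\Omega_j$ in $\Omega_{j+1}$ with the image $\nu$ of $P_{j+1}-P_j$. Split it as $\nu^+\oplus\nu^-$ according to the sign of $A$. Both summands are sums of trivial bundles and copies of $E$, so they are pulled back from $L_0$.

Near a compact flow box in $\Omega_j$, choose a tubular projection along a transversal and extend it by the flow. Use $v_j$ as the fibre coordinate. By proposition~\ref{split}(2), the base field in these coordinates is the product $(V_0,-Av)$. So $s$ is the usual operation on pseudoisotopies: we add a positive quadratic form on $\nu^+$ and a negative one on $\nu^-$, and then extend across a codimension zero inclusion.

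For a vector bundle $\mu$, write $\sigma^\pm_\mu$ for the two suspension operations. Up to homotopy, they commute with each other and with codimension zero inclusions. Igusa's stability theorem~\cite{igusa} says that $\sigma^+_\R$ is $k$-connected for manifolds of dimension at least $\max(2k+7,3k+4)$. Reversing time gives the same for $\sigma^-_\R$. If $\mu\oplus\mu'$ is trivial, then the composites of $\sigma_\mu^\pm$ and $\sigma_{\mu'}^\pm$, in either order, are iterates of $\sigma^\pm_\R$. Hence every $\sigma^\pm_\mu$ induces a bijection on $[Z,-]$ once the dimension is large.

Since $\dim M_j\to\infty$, we may replace $[Z,C(\Omega_j)]$ in the colimit by $[Z,\sC(M_j)]$. On this set
\[
\epsilon_\mu=(\sigma^+_\mu)^{-1}\sigma_\mu^-
\]
is a natural automorphism, and $\epsilon_{\mu\oplus\mu'}=\epsilon_\mu\epsilon_{\mu'}$. The functor $\sC$ acts on an embedding by positive suspension along the normal bundle, followed by extension~\cite{hatcher,wjr}. Thus $s$ is the functorial map composed with $\epsilon_{\nu^-}$.

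Let $\mu_j$ be the negative part of the image of $P_j$. The automorphisms $\epsilon_{\mu_j}^{-1}$ identify our direct system with the system of functorial maps. By lemma~\ref{omega}(3), its colimit is $[Z,\sC(\cP)]$.
\end{proof}

\section{The Comparison Theorem}\label{comparison}

It remains to compare $\cV$ with the spaces $C(\Omega_j)$. Every family of perturbations can be compressed into a model by approximation. The opposite passage uses theorem~\ref{lyapunov}.

\subsection{Reduced Perturbations}

\begin{defn}
A perturbation $\Delta$ is \emph{$j$-reduced} if
\begin{enumerate}
\item its size is at most $j$,
\item $\nabla v_j(\Delta)=0$ on $\cK_j$,
\item its restriction $\res_j\Delta$ to $W_j$ has compact support in $\Omega_j$, and
\item $\res_j\Delta\in C(\Omega_j)$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{criterion}
Suppose $\Delta$ satisfies \textup{(1)--(3)}. Then $\Delta\in\cV$ if and only if \textup{(4)} holds. In particular, two $j$-reduced families with the same restriction are linearly homotopic in $\cV$.
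\end{lemma}

\begin{proof}
A Lyapunov function excludes bounded entire orbits in $\Omega_j$.

Conversely, suppose $\Delta\notin\cV$. By theorem~\ref{lyapunov}, $V_0+\Delta$ has an entire trajectory in $\cK(\rho_j-1)$. By (2) and \eqref{vanish}, it lies in a compact subset of $W_j$. The action is bounded on it, so it meets the support of $\res_j\Delta$ at arbitrarily large positive and negative times. By lemma~\ref{omega}, it lies in a compact subset of $\Omega_j$. So (4) fails.
\end{proof}

\begin{lemma}[Reduction]\label{reduction}
Let $\Delta$ be a family in $\cV$ of size $C$. For all large $i$ there is an $i$-reduced family $\Delta^i$, of size at most $cC$, that is linearly homotopic to $\Delta$ in $\cV$.

If $\Delta$ is $j$-reduced and $cC\le j$, then for large $i$ we may take $\Delta^i$ to be $j$-reduced as well, with $\res_j\Delta^i=\res_j\Delta$.
\end{lemma}

\begin{proof}
Let $F$ be a family of Lyapunov functions for $V_0+\Delta$. Choose $R$ so that $dF(V_0+\Delta')<0$ outside $\{e\le R\}$ for every perturbation $\Delta'$ of size at most $cC$.

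On $\{e\le R\}$, the function $dF(V_0+\Delta)$ is bounded above by a negative constant, and $\nabla F$ is bounded in $L^2$. These bounds are unchanged by further stabilization. On the same set the vectors $\nabla\eta(\Delta)$ form a compact family in $L^4$, and they involve only finitely many linear factors. Therefore
\[
\|\Delta-\Pi_i\Delta\|_4\le c\,\|(1-P_i)\nabla\eta(\Delta)\|_4\longrightarrow0
\]
uniformly on $\{e\le R\}$.

Take $i$ with $cC\le i$ and $R+1<R_i$. Choose a cutoff $\chi$, with values in $[0,1]$, that equals $1$ on $\{e\le R\}$ and is supported where $\Pi_i$ is defined. We also require that its support meet $\{v_i=0\}\cap\cK_i$ inside $\{e<R+1\}$. This is possible because $e$ is continuous on that compact set. Put
\[
\Delta^i=\chi\,\Pi_i\Delta .
\]
For large $i$, $F$ is a Lyapunov function along the whole segment from $\Delta$ to $\Delta^i$. Conditions (1)--(3) hold by construction, and (4) follows from lemma~\ref{criterion}.

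Now suppose $\Delta$ is $j$-reduced. On $\cK_j$ we have $\nabla v_i(\Delta)=0$, so $\Delta^i=\chi\Delta$ there. Taking $R$ so large that $W_j\subset\{e\le R\}$ gives the last assertion.
\end{proof}

The cutoffs $\chi$ that equal $1$ on $\{e\le R\}$ and make $\Delta^i$ $i$-reduced form a convex set. So, for large $i$, the homotopy class of $\res_i\Delta^i$ does not depend on the choice.

\begin{lemma}[Extension]\label{extension}
Let $Y$ be a family in $C(\Omega_j)$. For all large $i$ there is an $i$-reduced family $\Delta$ such that $\nabla v_j(\Delta)=0$ everywhere, $\Delta|_{W_j}=Y$, and $\res_i\Delta$ is a suspension of $Y$. At each parameter value, the size of $\Delta$ is at most $2\sup\|Y\|_4$.
\end{lemma}

\begin{proof}
Let $S$ be a compact set containing the supports. Near $S$ in $\cK_\infty$, the spaces $\ker\nabla v_j$ form a vector bundle of finite rank that extends $TW_j$. Choose a retraction $p$ from a neighbourhood of $S$ to $\Omega_j$. On a smaller neighbourhood choose an isomorphism
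\[
\Psi\colon p^*TW_j\to\ker\nabla v_j
\]
that is the identity over $W_j$ and has $L^4$ norm at most $2$.

Fix $i>j$ with $i\ge2\sup\|Y\|_4$, and put
\[
\Delta=\chi\,\Psi(Y\circ p).
\]
Here $\chi$ equals $1$ on $S$, is supported in the domain of $\Psi$, and restricts on $W_i$ to a function supported in a thin neighbourhood of $S$. Then $\res_i\Delta$ is a suspension of $Y$, so it lies in $C(\Omega_i)$. Finally, $\nabla v_j(\Delta)=0$ implies $\nabla v_i(\Delta)=0$.
\end{proof}

\begin{lemma}[Compatibility]\label{compatible}
If a family $\Delta$ is both $j$-reduced and $i$-reduced, with $i>j$, then $[\res_i\Delta]=s[\res_j\Delta]$.
\end{lemma}

\begin{proof}
Let $S$ be a compact set containing the supports of $\res_j\Delta$. Choose a cutoff $\chi$ that equals $1$ on $S$ and whose restriction to $W_i$ is supported in a thin neighbourhood of $S$. For $t\in[0,1]$, the perturbations $(1-t+t\chi)\Delta$ are all $j$-reduced. By lemma~\ref{criterion} they lie in $\cV$. By the same lemma they are therefore $i$-reduced. At $t=1$, the restriction to $W_i$ is a suspension of $\res_j\Delta$.
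\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{theorem}\label{compare}
The assignment $\tau[\Delta]=[\res_i\Delta^i]$, for $i$ large, defines a natural bijection
\[
\tau\colon[Z,\cV]\longrightarrow\colim_j[Z,C(\Omega_j)].
\]
\end{theorem}

\begin{proof}
Applying lemma~\ref{reduction} to a homotopy shows that homotopic families have homotopic reductions for all large $i$. By lemmas~\ref{reduction} and~\ref{compatible}, if $\Delta$ is $j$-reduced and has size at most $j/c$, then
\begin{equation}\label{star}
[\res_i\Delta^i]=s[\res_j\Delta]\qquad\text{for all large }i .
\end{equation}
For a general family $\Delta$, apply \eqref{star} to $\Delta^j$ with $j$ large. Since $\Delta^j$ is homotopic to $\Delta$, we get $[\res_i\Delta^i]=s[\res_j\Delta^j]$ for all $i$ large relative to $j$. So $\tau$ is well defined, and it is natural in $Z$.

To prove surjectivity, let $Y$ be a family in $C(\Omega_j)$. Apply lemma~\ref{extension} with $i\ge2c\sup\|Y\|_4$. The resulting family $\Delta$ lies in $\cV$ by lemma~\ref{criterion}. By \eqref{star}, applied at level $i$, we have $\tau[\Delta]=[Y]$.

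To prove injectivity, suppose $\tau[\Delta_0]=\tau[\Delta_1]$, where both families have size at most $C$. For some $j\ge2cC$, as large as we like, there is a homotopy $Y_t$ in $C(\Omega_j)$ from $\res_j\Delta_0^j$ to $\res_j\Delta_1^j$. Lemma~\ref{extension} extends it to a homotopy $\widetilde\Delta_t$, which lies in $\cV$ by lemma~\ref{criterion}.

For $t=0,1$, the family $\widetilde\Delta_t$ has size at most $2cC\le j$. It is therefore $j$-reduced, with the same restriction as $\Delta_t^j$. By lemma~\ref{criterion} the two are homotopic in $\cV$. Hence
\[
\Delta_0\simeq\Delta_0^j\simeq\widetilde\Delta_0\simeq\widetilde\Delta_1\simeq\Delta_1^j\simeq\Delta_1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}]
Propositions~\ref{local}, \ref{FV}, and~\ref{tower}, together with theorem~\ref{compare}, give a bijection
\[
[Z,\sC(\cP)]\cong[Z,\cD]
\]
that is natural in the finite complex $Z$. The space $\cP$ has countable homotopy type, so $\sC(\cP)$ is weakly equivalent to a countable complex. Exhaust that complex by finite subcomplexes. The bijection gives compatible homotopy classes of maps from these subcomplexes to $\cD$. They assemble to a map $\phi\colon\sC(\cP)\to\cD$ that induces the bijection.

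The map $\phi$ is bijective on components and injective on homotopy groups. The fundamental groups of $\sC(\cP)$ are abelian. Taking $Z=S^1\vee S^1$ shows that those of $\cD$ are abelian too. Taking $Z=S^1$ then shows that $\phi$ is onto on $\pi_1$, and taking $Z=S^k$ shows that it is onto on $\pi_k$. So $\phi$ is a weak equivalence. The equivalence $\sC(\cP)\simeq\Omega^2\Wh(\cP)$ is the theorem of~\cite{wjr}.
\end{proof}

\section{Examples and the Twisted Case}\label{examples}

Theorem~\ref{main} translates computations in algebraic $K$-theory into statements about Lagrangians. We record a few, and then describe what we expect when the polarization is not trivial.

\subsection{Computations}

\begin{cor}
Let $(L_0,L_1)$ be a trivially polarized pair for which $\cD$ and $\cP$ are not empty.
\begin{enumerate}
\item If every component of $\cP$ is simply connected, then $\cD$ is connected.
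\item For every $k\ge1$, the group $\pi_{4k-1}\cD$ has an element of infinite order.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Cerf's theorem~\cite{cerf} that the pseudoisotopy space of a simply connected manifold of high dimension is connected. For (2), the space $\sC(*)$ is a retract of $\sC(\cP)$, and $\pi_{4k-1}\sC(*)$ has rank one~\cite{fh}.
\end{proof}

\begin{example}
For two disjoint conical lines in $\C$, the path space is contractible. Rognes's calculation of $\pi_*\Wh(*)$~\cite{rognes2,rognesodd} gives the following groups.
\[
\begin{array}{c|cccccccc}
k&0&1&2&3&4&5&6&7\\ \hline
\pi_k\cD&0&\Z/2&0&\Z&0&\Z/2&0&\Z\oplus\Z/2
\end{array}
\]
\end{example}

\begin{example}
Two distinct cotangent fibres of $T^*Q$, for $Q$ closed, form a trivially polarized pair with $\cP\simeq\Omega Q$. So $\cD\simeq\Omega^2\Wh(\Omega Q)$. When $Q=S^2$, the circle is a retract of $\Omega Q$, and $\pi_0\sC(S^1)$ is infinite~\cite{hw}. So $\cD$ has infinitely many components.
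\end{example}

\begin{example}
Plumb three copies of $T^*S^n$ in a chain, with $n\ge3$, and let $L_0$ and $L_1$ be the two outer zero sections. The three vertical polarizations can be joined by rotations at the plumbing points, so this pair of closed Lagrangians is trivially polarized. Its path space is connected and simply connected. Any two Hamiltonian disjunctions of these spheres are therefore stably homotopic, although there are noncontractible three-parameter families of disjunctions.
\end{example}

\subsection{Nontrivial Polarizations}

Sections~\ref{functions} and~\ref{flows} apply to every polarization. In general, then, stable disjunctions correspond to perturbed Floer flows without bounded trajectories. What fails for a nontrivial polarization is the existence of the global projections $P_j$. The finite-dimensional models then exist only locally on $\cP$, and they differ on overlaps by suspensions. This is the kind of gluing data that defines the bundles of categories of spectra, or \emph{haunts}, of~\cite{douglas}. It suggests the following statement, which we have not proved.

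\begin{conj}
Let $H$ be the haunt on $\cP$ determined by the polarization, and let $\Wh(\cP;H)$ be the cofibre of the assembly map from the corresponding twisted stable homotopy of $\cP$ to the algebraic $K$-theory of finite specters for $H$. If $\cD$ is not empty, then $\cD\simeq\Omega^2\Wh(\cP;H)$.
\end{conj}

For connected $\cP$, specters are modules over a Thom ring spectrum on $\Omega\cP$~\cite{douglas}. The conjecture would therefore give a symplectic interpretation to the $K$-theory of these ring spectra, as theorem~\ref{main} does for the spherical group ring.

\end{document}
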